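\documentclass[a4paper,11pt,oneside,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathsf{S}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\RE}{\operatorname{Re}}

\begin{document}
\title[Rigidity of planar and Cauchy RWRS]{Rigidity of Planar and Cauchy Random Walks in Random Scenery}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

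\begin{abstract}
We show that every factor map between Random Walks in Random Sceneries of positive entropy is induced by an orbit map between the sceneries, under mild moment and recurrence conditions on the walks. It follows that a planar system of this kind determines its scenery up to an asymptotically isometric Kakutani equivalence, and that planar and Cauchy systems are never factors of one another. The key step is to prove that the returns of one walk are, up to a tight error, returns of the other.
\end{abstract}

\section{Introduction}

Ornstein's theorem \cite{Orn} classifies Bernoulli automorphisms by their entropy. The best known natural $K$-automorphisms outside this class are the Random Walks in Random Scenery (RWRS). Kalikow \cite{Kal} proved that the RWRS driven by simple random walk on $\ZZ$ is not Bernoulli, and den Hollander and Steif \cite{dHS} extended this to the plane and to many other recurrent walks. For a recurrent walk the scenery adds nothing to the entropy of the system. This raises the question of what the system remembers about the walk and the scenery from which it was built.

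Aaronson \cite{Aar} introduced relative complexity and used it to recover the entropy of the scenery, for $\alpha$-stable walks with $1<\alpha\le2$ and for isomorphisms which preserve the factor generated by the steps. Deligiannidis and Kosloff \cite{DK} computed the relative complexity for planar and Cauchy walks, whose scaling limits have no local times. For arbitrary factor maps, Austin \cite{Aus} proved that the scenery entropy is monotone over a fixed one-dimensional walk of Brownian type. The corresponding results for endomorphisms are due to Heicklen, Hoffman and Rudolph \cite{HHR} and Ball \cite{Ball}. More recently Carrasco-Vargas \cite{CV} showed that if the random walk is replaced by a deterministic walk over a rotation, then the system determines its scenery up to flip isomorphism.

To describe the problem informally, take a random walk $S_n$ on $\ZZ^d$ and an independent stationary colouring of $\ZZ^d$. The RWRS records at each time the step taken and the colour seen. A factor map between two such processes is a stationary code, and nothing obviously prevents it from using the steps of the first process to manufacture the colours of the second. For transient walks and i.i.d.\ colours this does happen, since the processes are then Bernoulli \cite{dHS}. Relative complexity does not address such codes. Moreover it records only the product of the scenery entropy and the size of the range. It therefore cannot separate two sceneries of equal entropy, nor a planar walk from a Cauchy walk, since both have a range of order $n/\log n$.

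We show that for recurrent walks satisfying a mild condition no such code exists. Under any factor map, the second scenery is a translate of a function of the first scenery alone, and the second walk is the image of the first up to a coboundary (Theorem \ref{thm:main}). This has three consequences.
\begin{itemize}
\item Factor maps preserve the stable index of the walk, and also its dimension if the first scenery is i.i.d.\ (Theorem \ref{thm:factor}). So Kalikow's process, the Cauchy process and the planar process are pairwise incomparable.
\item Isomorphic planar systems have Kakutani equivalent sceneries, through a map which is asymptotically an isometry for the covariances of the walks (Theorem \ref{thm:iso}).
\item Planar systems remember Euclidean geometry. For an explicit family of sceneries of equal entropy, the isomorphism class determines a convex polygon up to congruence (Corollary \ref{cor:polygon}).
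\end{itemize}

The proof compares the images of two independent walks in the same scenery, by means of a hybrid walk which has the past of one and the future of the other. The comparison shows that a sparse pattern in one image scenery is copied in the other, by a map which is cheap to describe. A reverse martingale gives this at all large scales simultaneously. A scenery of positive entropy does not contain two distant copies of such a pattern, so the image walk must come back when the original walk does. The use of Cantor-like sets of times goes back to Kalikow \cite{Kal} and Austin \cite{Aus}, and it was Austin who treated the scenery as the information common to past and future. To move between sites in a measure preserving way we use the matching from Liggett's extra head scheme \cite{Lig}.

Section \ref{sec:prelim} collects the ergodic theory we need and Section \ref{sec:statement} states the results. Section \ref{sec:returns} contains the theorem on returns, from which the main theorem is deduced in Section \ref{sec:main}. Sections \ref{sec:factor} and \ref{sec:iso} prove the consequences. The proofs of some standard estimates are in the Appendix.

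\section{Preliminaries}\label{sec:prelim}

Probability spaces are standard, actions are measure preserving, and identities hold almost everywhere. The dimensions $d,d'$ are $1$ or $2$, and $e_i$ are the standard basis vectors. We write $C$ for a generic positive constant.

\subsection{Orbit maps and Kakutani equivalence}
Let $(Y,\nu,\cS)$ be an ergodic action of $\ZZ^d$ and $(Y',\nu',\cS')$ an ergodic action of $\ZZ^{d'}$. An \emph{orbit map} is a pair of measurable maps $f:Y\to Y'$ and $c:\ZZ^d\times Y\to\ZZ^{d'}$ such that $f_*\nu\ll\nu'$ and
\[
f(\cS_vy)=\cS'_{c(v,y)}f(y),\qquad c(u+v,y)=c(u,y)+c(v,\cS_uy).
\]
It is \emph{bounded} if each function $c(v,\cdot)$ is bounded. In that case $Mv:=\int c(v,y)\,\rd\nu(y)$ defines a linear map $M:\RR^d\to\RR^{d'}$, and by the ergodic theorem for cocycles \cite{BD},
\begin{equation}\label{eq:linear}
c(v,y)=Mv+o(|v|)\quad\text{as }|v|\to\infty,\text{ for almost every }y.
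\end{equation}

Let $M\in GL_d(\RR)$. Two free ergodic $\ZZ^d$ actions are \emph{$M$-Kakutani equivalent} if there is an orbit map satisfying \eqref{eq:linear} which is a stable orbit equivalence on some set $A$ of positive measure. This means that $f$ is injective on $A$, that it carries the normalised measure of $A$ to that of $f(A)$, and that two points of $A$ lie in the same orbit exactly when their images do. This is the multidimensional Kakutani equivalence of \cite{Kat,dJR}. When $d=1$, $f$ is monotone along orbits on a smaller set, so that $\cS$ and $\cS'^{\pm1}$ have isomorphic induced transformations.

\subsection{Basic facts}
An ergodic $\ZZ^d$ action of positive entropy is free. By Sinai's theorem for $\ZZ^d$ \cite{OW}, it admits a measurable $\chi:Y\to\{0,1\}$ such that the variables $\chi\circ\cS_v$ are i.i.d.\ and not constant.

Let $T$ be an automorphism of a probability space and $\theta$ an integer valued measurable function. If $n\mapsto n+\theta(T^nz)$ is injective for almost every $z$, then $z\mapsto T^{\theta(z)}z$ is an automorphism. Indeed it is injective, and it is a power of $T$ on each level set of $\theta$.

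For finite valued random variables, Shannon entropy and mutual information satisfy
\begin{equation}\label{eq:info}
H(X)\le H(X\mid A)+H(X\mid A')+I(A;A').
\end{equation}
Finally we need a form of the Moore--Schmidt theorem \cite{MS}. A proof is in the Appendix.

\begin{lemma}\label{lem:tight}
Let $\rho$ be an automorphism of a probability space $(X,m)$, not necessarily ergodic, and let $D:X\to\ZZ^d$ be measurable. If the sums $\sum_{j<i}D\circ\rho^j$, $i\ge1$, are tight, then $D=b\circ\rho-b$ for some measurable $b:X\to\ZZ^d$.
\end{lemma}

\section{The skew products and statement of the main theorem}\label{sec:statement}

Let $\xi$ be a $\ZZ^d$-valued random variable whose support generates the group $\ZZ^d$, and let $\phi_\xi$ be its characteristic function. Let $\Omega=(\ZZ^d)^{\ZZ}$, with the shift $\sigma$ and the measure $\PP$ under which the coordinates are independent copies of $\xi$. The two-sided walk is given by $S_0=0$ and $S_{n+1}(w)-S_n(w)=w_n$. Its truncated Green function is $G(n)=\sum_{i=0}^n\PP(S_i=0)$. Our general assumption is the following.
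\begin{description}
\item[A0] $\EE|\xi|^\kappa<\infty$ for some $\kappa\in(0,1]$, and there is an integer $K$ such that $G(n^K)\ge2G(n)$ for all large $n$.
\end{description}
It implies recurrence. By Lemma \ref{lem:basic} below it holds in each of the next two cases, which include the walks of \cite{DK} and both simple random walks.
\begin{description}
\item[A1] $d=1$ and $1-\phi_\xi(t)\sim\psi(t):=\gamma|t|^\alpha$ as $t\to0$, where $\gamma>0$ and $1\le\alpha\le2$. The Cauchy case is $\alpha=1$.
\item[A2] $d=2$ and $\xi$ is centred, with finite non-singular covariance matrix $\Sigma$. Then $1-\phi_\xi(t)\sim\psi(t):=\frac12\langle t,\Sigma t\rangle$, and we put $\alpha=2$.
\end{description}

A \emph{scenery} is an ergodic $\ZZ^d$ action $(Y,\nu,\cS)$. The RWRS with jump $\xi$ and this scenery is the automorphism
\[
T(w,y)=(\sigma w,\cS_{w_0}y)\quad\text{of}\quad(Z,m)=(\Omega\times Y,\PP\times\nu).
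\]
It is ergodic, by Kakutani's random ergodic theorem. Objects attached to a second RWRS $T'$ carry primes. Given a factor map $\Phi:Z\to Z'$, we write $\Phi(z)=(w'(z),y'(z))$ and $S'_n(z)=S'_n(w'(z))$. Thus
\begin{equation}\label{eq:equiv}
y'(T^nz)=\cS'_{S'_n(z)}\,y'(z).
\end{equation}

\begin{theorem}\label{thm:main}
Suppose that $\xi$ and $\xi'$ satisfy \textbf{\textup{A0}} and that $h(\cS')>0$. For every factor map $\Phi$ from $T$ to $T'$ there are an orbit map $(f,c)$ from $\cS$ to $\cS'$ and a measurable $b:Z\to\ZZ^{d'}$ such that, for almost every $z=(w,y)$ and all $n\in\ZZ$,
\begin{equation}\label{eq:main}
y'(z)=\cS'_{b(z)}f(y),\qquad S'_n(z)=c(S_n(w),y)+b(T^nz)-b(z).
\end{equation}
\end{theorem}

\begin{theorem}\label{thm:factor}
Suppose that each of $\xi,\xi'$ satisfies \textbf{\textup{A1}} or \textbf{\textup{A2}}, that $h(\cS')>0$, and that $T'$ is a factor of $T$.
\begin{itemize}
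\item[(a)] Then $\alpha=\alpha'$.
\item[(b)] If $\cS$ is the shift of a finite valued i.i.d.\ field, then also $d=d'$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:iso}
Suppose that each of $\xi,\xi'$ satisfies \textbf{\textup{A1}} or \textbf{\textup{A2}}, that both sceneries have positive entropy, and that $T$ and $T'$ are isomorphic. Then $d=d'$, $\alpha=\alpha'$, and the sceneries are $M$-Kakutani equivalent, through a bounded orbit map, for a matrix $M$ such that $\psi'(t)=\psi(M^\top t)$. In the planar case this says that
\[
\Sigma'=M\Sigma M^\top .
\]
\end{theorem}

\begin{remark}
The maps in these theorems need not respect the factors generated by the steps. If $Y$ is a single point there is no orbit map into a free action, so Theorem \ref{thm:main} contains the non-Bernoulli theorems of \cite{Kal,dHS} for simple random walk. The entropy assumption cannot be omitted, since a rotation as scenery gives a Bernoulli system \cite{AS}. We make no claim that Kakutani equivalence of the sceneries is sufficient for isomorphism.
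\end{remark}

For an application, take primitive vectors $u_1,\dots,u_J\in\ZZ^2$ and positive numbers $h_0,\dots,h_J$. Let $y_0$ be an i.i.d.\ field on $\ZZ^2$ of entropy $h_0$, and for $1\le i\le J$ let $y_i$ be an i.i.d.\ sequence of entropy $h_i$. All of these are finite valued and independent. Give $v\in\ZZ^2$ the colour
\[
\big(y_0(v),\,y_1(\langle u_1,v\rangle),\dots,y_J(\langle u_J,v\rangle)\big).
\]
We call the resulting scenery \emph{striped}. It is ergodic and has entropy $h_0$. Its \emph{polygon} is the Minkowski sum of segments $P=\sum_{i=1}^Jh_i[-u_i,u_i]$.

\begin{corollary}\label{cor:polygon}
If the RWRS driven by planar simple random walk in two striped sceneries are isomorphic, then the two polygons are congruent.
\end{corollary}

Fixing $h_0$ gives a continuum of pairwise non-isomorphic planar systems, all with the same relative complexity by \cite{DK}. Each of them has a one-dimensional RWRS as a factor, so the assumption in Theorem \ref{thm:factor}(b) cannot be omitted.

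\section{The returns of the random walk}\label{sec:returns}

In this section the assumptions of Theorem \ref{thm:main} are in force and $\Phi$ is fixed. Let $\tau_i(w)$ be the time of the $i$-th return of $S_n(w)$ to $0$.

\begin{theorem}\label{thm:returns}
The random variables $S'_{\tau_i(w)}(w,y)$, $i\ge1$, are tight under $m$.
\end{theorem}

\subsection{Auxiliary results}
The next two lemmas are proved in the Appendix. Put $\ell(n)=\#\{0\le i\le n:S_i=0\}$, so that $\tau_i>n$ exactly when $\ell(n)\le i$.

\begin{lemma}\label{lem:basic}
Under \textbf{\textup{A0}} the following hold, for $n\ge1$ and $x>0$.
\begin{enumerate}[\upshape(i)]
\item $\sup_v\PP(S_n=v)\le Cn^{-1/2}$.
\item $\PP(|S_n|>x)\le Cnx^{-\kappa}$, and $\sup_{i\in\ZZ}(|S_i|-|i|^{3/\kappa})<\infty$ almost surely.
\item The mean number of visits to any site during $n+1$ consecutive times is at most $G(n)$. Also $G(3n)\le3G(n)$, $\EE\,\ell(n)^2\le2G(n)^2$ and $\PP(\ell(n)\le x)\le5x/G(n)$.
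\end{enumerate}
Each of \textbf{\textup{A1}} and \textbf{\textup{A2}} implies \textbf{\textup{A0}}. In these cases $\RE(1-\phi_\xi(t))\asymp|1-\phi_\xi(t)|\asymp|t|^\alpha$ on $[-\pi,\pi]^d$. Moreover $G(n)\asymp\log n$ if $\alpha=d$, and $G(n)\asymp n^{1-1/\alpha}$ otherwise.
\end{lemma}

For $u\in\ZZ^d$, let $\theta_u(w)$ be the least $n\ge0$ such that the walk visits $0$ and $u$ equally often during $[0,n]$. It depends only on $(w_i)_{i\ge0}$.

\begin{lemma}\label{lem:transport}
Assume \textbf{\textup{A0}}.
\begin{enumerate}[\upshape(i)]
\item Almost surely $\theta_u<\infty$, $S_{\theta_u}=u$, and $n\mapsto n+\theta_u(\sigma^nw)$ is injective.
\item There is $C_0\ge2$ such that $\PP\big(\theta_u>\exp(L^{C_0})\big)\le L^{-2}$ for all large $L$ and all $|u|\le e^{L^2}$.
\end{enumerate}
\end{lemma}

\subsection{Blocks and copies}
Choose $\kappa$ and $C_0$ which serve for both walks. The argument depends on a large integer $r$, and the constants $C$ do not depend on $r$. For $j\ge0$ put
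\[
n_j=16^jr^4,\qquad L_j=\log n_j,\qquad N_j=\big\lceil\exp(L_j^{C_0})\big\rceil,\qquad R_j=\exp(L_j^{C_0+1}).
\]
For $\varrho>0$ let
\[
\DD=\big\{z\in Z:\ |S'_n(z)|\le\varrho+|n|^{3/\kappa}\text{ for all }n\in\ZZ\big\}.
\]
By Lemma \ref{lem:basic}(ii), $m(\DD)\to1$ as $\varrho\to\infty$. We always choose $\varrho$ before $r$. For large $r$ and all $j$,
\begin{equation}\label{eq:scales}
n_j\le N_j\le\tfrac14N_{j+1},\qquad R_j\le\tfrac14R_{j+1},\qquad r+\varrho+(2N_j)^{3/\kappa}\le\tfrac12R_j,\qquad\sum_{i\ge0}L_i^{-2}\le\frac C{\log r}.
\end{equation}
If $u$ is independent of the walk and distributed as $S_{-n_j}$, then Lemmas \ref{lem:basic}(ii) and \ref{lem:transport}(ii) give, for large $r$,
\begin{equation}\label{eq:jump}
\PP(\theta_u>N_j)\le2L_j^{-2}.
\end{equation}
The same holds for the primed walk.

Let $\chi:Y'\to\{0,1\}$ be given by Sinai's theorem, and let $p<1$ be the larger of the probabilities of its two values. The \emph{colour} of $v\in\ZZ^{d'}$ is $\eta_v(z)=\chi(\cS'_vy'(z))$. Under $m$ the colours are i.i.d.\ and independent of $w'$. Define the \emph{blocks}
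\[
\sB(z,v)=\big(\eta_{v+ie_1}(z)\big)_{0\le i<r},\qquad\sB(z)=\sB(z,0).
\]
By \eqref{eq:equiv}, $\sB(T^nz,v)=\sB(z,S'_n(z)+v)$.

We will read blocks along the Cantor set of times
\[
t_a=-\sum_{j<k}a_jn_j,\qquad a=(a_0,\dots,a_{k-1})\in\{0,1\}^k .
\]
Let $\CC$ be the set of $z$ such that $S'_t(z)\in\{ie_1:|i|<r\}$ for some non-zero finite sum $t=\sum_j\epsilon_jn_j$ with $\epsilon_j\in\{0,\pm1\}$. There are $2\cdot3^j$ such sums with top index $j$, and each has $|t|\ge n_j/2$. So Lemma \ref{lem:basic}(i) gives
\begin{equation}\label{eq:crowded}
m(\CC)\le C\sum_{j\ge0}3^j\,r\,n_j^{-1/2}\le C/r .
\end{equation}

Let $F\subset\{0,1\}^k$. A map $g:F\to\ZZ^{d'}$ is \emph{tame of order $k$} if $|g(a)|\le R_k$ for all $a\in F$, and
\[
|g(a)-g(\tilde a)|\le R_j\quad\text{whenever }1\le j\le k\text{ and }a_i=\tilde a_i\text{ for all }i\ge j.
\]
A restriction of a tame map is tame. Counting all possible domains,
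\begin{equation}\label{eq:count}
\#\{\text{tame maps of order }k\}\le\exp\big(C2^k(\log r)^{C_0+1}\big).
\end{equation}
To see this, fix $F$ and an ordering of it. The first value of $g$ has at most $(3R_k)^2$ possibilities. For each later $a$, let $j\ge1$ be least such that an earlier element agrees with $a$ in all coordinates $i\ge j$. Then $g(a)$ has at most $(3R_j)^2$ possibilities, given the earlier values. A given $j$ occurs at most $2^{k-j+1}$ times, and $\sum_j2^{-j}\log(3R_j)\le C(\log r)^{C_0+1}$. This proves \eqref{eq:count}.

For $z^*,z\in Z$, a \emph{copy of $z^*$ in $z$} is a tame map $g:F\to\ZZ^{d'}$ such that
\[
T^{t_a}z^*\notin\CC\quad\text{and}\quad\sB(T^{t_a}z^*)=\sB(z,g(a))\qquad\text{for all }a\in F.
\]
The first condition ensures that the blocks $\sB(T^{t_a}z^*)$, $a\in F$, occupy pairwise disjoint sets of sites. Let $\Delta_k(z^*,z)$ be the minimum of $1-2^{-k}\#F$ over all copies of order $k$.

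Let $\mu$ be the law of the pair $(z^*,z)=((w^*,y),(w,y))$, where $(w^*,w,y)$ has law $\PP\times\PP\times\nu$. This describes two independent walks in the same scenery. The first proposition produces a copy at one large scale, and the second at all large scales at once.

\begin{proposition}\label{prop:one}
Let $\varepsilon>0$. If $r$ is large enough, then $\limsup_{k\to\infty}\int\Delta_k\,\rd\mu\le\varepsilon$.
\end{proposition}

\begin{proposition}\label{prop:all}
Let $\varepsilon>0$. If $r$ is large enough, there is $k_0$ with the following property. Let $(z^*,z)$ have law $\mu$, let $(\omega_j)_{j\ge k_0}$ be fair bits independent of each other and of $(z^*,z)$, and put
\[
z^*_k=T^{\sum_{k_0\le j<k}\omega_jn_j}z^* .
\]
Then with probability at least $1-\varepsilon$ we have $\Delta_k(z_k^*,z)\le1/4$ for every $k\ge k_0$.
\end{proposition}

We deduce the theorem first and prove the propositions afterwards.

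\subsection{Proof of Theorem \ref{thm:returns}}
Fix $\varepsilon>0$, take $r$ large, and use the notation of Proposition \ref{prop:all}. Define $\gamma_0>0$ by $2^{\gamma_0}=p^{-1/4}$. For a tame map $g$ put $V(g)=\{g(a)+ie_1:a\in F,\ 0\le i<r\}$. We exclude two kinds of event.

Let $E_k$ be the event that there is a copy $g$ of $z_k^*$ in $z$, of order $k$, with $\#F\ge2^{k-1}$ and $\#V(g)\le\gamma_0r2^k$. Fix $g$ and a colouring of $V(g)$. Together they prescribe the blocks $\sB(T^{t_a}z_k^*)$, $a\in F$. The point $z_k^*$ has law $m$. The positions of these blocks, and the conditions $T^{t_a}z_k^*\notin\CC$, depend only on $w'(z^*_k)$, which is independent of the colours of $z_k^*$. Hence the conditions and the prescription hold together with probability at most $p^{r2^{k-1}}$. Summing over the colourings, each $g$ contributes at most $p^{r2^k/4}$ to the probability of $E_k$.

Let $E'_k$ be the event that there are tame maps $g,\tilde g$ of order $k$ with the same domain $F$, and a vector $v$, such that
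\[
\#V(g)>\gamma_0r2^k,\qquad3R_k<|v|\le3R_{k+1},\qquad\sB(z,g(a))=\sB(z,v+\tilde g(a))\ \text{ for all }a\in F.
\]
By \eqref{eq:scales} the sets $V(g)$ and $v+V(\tilde g)$ are disjoint, so the colours on the second prescribe those on the first. Each triple $(g,\tilde g,v)$ therefore contributes at most $p^{\gamma_0r2^k}$.

There are at most $(9R_{k+1})^2$ vectors $v$. By \eqref{eq:count} there is $c_0>0$, independent of $r$ and $k$, such that $E_k\cup E_k'$ has probability at most
\[
\exp\Big(-2^k\big(c_0r-C(\log r)^{C_0+1}\big)\Big).
\]
For large $r$ the sum over $k\ge k_0$ is less than $\varepsilon$.

Now fix $i$ and put $v=S'_{\tau_i}(z)$. Since $T^{\tau_i}z=(\sigma^{\tau_i}w,y)$, the triples $(z^*,z,\omega)$ and $(z^*,T^{\tau_i}z,\omega)$ have the same law. So with probability at least $1-3\varepsilon$ the conclusion of Proposition \ref{prop:all} holds for both triples, and none of the events $E_k,E'_k$ occurs. Suppose that in this case $|v|>3R_{k_0}$, and choose $k\ge k_0$ with $3R_k<|v|\le3R_{k+1}$. Take copies $g$ of $z_k^*$ in $z$ and $\tilde g$ of $z_k^*$ in $T^{\tau_i}z$, of order $k$, each defined on at least three quarters of $\{0,1\}^k$. Restrict them to their common domain $F$. Then $\#F\ge2^{k-1}$, and for $a\in F$
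\[
\sB(z,g(a))=\sB(T^{t_a}z_k^*)=\sB(T^{\tau_i}z,\tilde g(a))=\sB(z,v+\tilde g(a)).
\]
According to the size of $V(g)$, either $E_k$ or $E_k'$ occurs, which is a contradiction. Thus $m(|S'_{\tau_i}|>3R_{k_0})\le3\varepsilon$ for every $i$. \qed

\subsection{Proof of Proposition \ref{prop:one}}
Fix $\delta>0$. Choose $\varrho$ so that $m(\DD)\ge1-\delta^2$, and then $r$ large. Given $(z^*,z)$ with law $\mu$, form the hybrid
\[
\hat z=(\hat w,y),\qquad\hat w_n=w_n^*\ \text{ for }n<0,\qquad\hat w_n=w_n\ \text{ for }n\ge0 .
\]
It has law $m$. Write $\hat w'=w'(\hat z)$ and $\hat S_n=S_n'(\hat z)$, and let $N=N_k$.

\medskip\noindent\emph{Negative times.} There are functions $\sB_n$, depending only on $y$ and $(w_i)_{i<n}$, such that $m(\sB_n\ne\sB)\to0$. For $t\le0$ the function $\sB_{|t|}\circ T^t$ depends only on $y$ and $(w_i)_{i<0}$, so it takes the same value at $z^*$ and $\hat z$. Hence
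\begin{equation}\label{eq:past}
\mu\big(\sB(T^tz^*)\ne\sB(T^t\hat z)\big)\le2m(\sB_{|t|}\ne\sB)\longrightarrow0\quad\text{as }t\to-\infty .
\end{equation}

\medskip\noindent\emph{Positive times.} Call $s\ge0$ \emph{faulty} if $\sB(T^sz)\ne\sB(T^s\hat z)$ or $T^sz\notin\DD$. Let $\mathcal F_s$ be the $\sigma$-algebra on $Z$ generated by $y$ and $(w_i)_{i\ge-s}$, and put
\[
\beta_s=1-\sum_{x\in\{0,1\}^r}\one\{\sB=x\}\;m\big(\{\sB=x\}\cap\DD\mid\mathcal F_s\big).
\]
Given $\hat z$, the point $T^sz$ is obtained from $T^s\hat z$ by resampling the steps of index less than $-s$. So the conditional probability that $s$ is faulty is $\beta_s(T^s\hat z)$. By martingale convergence, $\beta_s\to\one_{Z\setminus\DD}$ almost surely. Hence there is $s_0$, not depending on $k$, such that $\beta^*=\sup_{s\ge s_0}\beta_s$ satisfies $\|\beta^*\|_2\le2\delta$. For $-N\le t\le0$, invariance of $m$, the Cauchy--Schwarz inequality and Lemma \ref{lem:basic}(iii) give
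\begin{equation}\label{eq:future}
\begin{split}
\EE\,\#\{0\le s\le2N:\hat S_s=\hat S_t,\ s\text{ faulty}\}
&\le s_0+\int\beta^*\sum_{n=0}^{3N}\one\{S'_{-n}=0\}\,\rd m\\
&\le s_0+9\delta\,G'(N).
\end{split}
\end{equation}

\medskip\noindent\emph{Joining negative to positive times.} A \emph{start} is a time $s\in[0,N]$ with $\hat S_s=0$. Given a start $s$ and $a\in\{0,1\}^k$, begin with the pair of times $(0,s)$. Go through the indices $j$ with $a_j=1$ in decreasing order, and at each of them replace the current pair $(t,s)$ by
\[
\big(t-n_j,\ s+\theta'_u(\sigma^s\hat w')\big),\qquad\text{where }u=\hat S_{t-n_j}-\hat S_t .
\]
The relation $\hat S_s=\hat S_t$ holds throughout, and the final pair has the form $(t_a,s_a)$. Neither $t$ nor $u$ depends on the start. So by Lemma \ref{lem:transport}(i), at each stage the current $s$ is an injective function of the start.

Say that the start is \emph{good for $a$} if the jump of $s$ made at each index $j$ is at most $N_j$, and $s_a$ is not faulty. Until the first failure of these conditions, \eqref{eq:scales} gives $-N\le t\le0\le s\le2N$. For fixed $t\le0\le s$, the vector $u$, the event $\{\hat S_s=\hat S_t\}$ and the future of $\hat w'$ from time $s$ involve disjoint sets of steps of the i.i.d.\ sequence $\hat w'$. Therefore \eqref{eq:jump} gives
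\begin{equation}\label{eq:edges}
\EE\,\#\{0\le s\le2N:\hat S_s=\hat S_t,\ \theta'_u(\sigma^s\hat w')>N_j\}\le2L_j^{-2}G'(3N)\le6L_j^{-2}G'(N).
\end{equation}
By injectivity, the expected number of starts whose first failure occurs at a given stage is bounded by \eqref{eq:edges} or \eqref{eq:future}. We have $6\sum_jL_j^{-2}\le\delta$ for large $r$, and $s_0\le\delta G'(N)$ for large $k$. So for every $a$, the expected number of starts which are not good for $a$ is at most $11\delta G'(N)$.

By Lemma \ref{lem:basic}(iii), there are more than $\sqrt\delta\,G'(N)$ starts outside an event of probability $5\sqrt\delta$. Choose a start which is good for as many $a$ as possible. The proportion of $a$ for which it is not good is at most the average of this proportion over all starts. Its expectation is therefore at most $5\sqrt\delta+11\sqrt\delta$.

Let $F$ be the set of $a$ for which the chosen start is good, $T^{t_a}z^*\notin\CC$, and $\sB(T^{t_a}z^*)=\sB(T^{t_a}\hat z)$. Put $g(a)=S'_{s_a}(z)$. For $a\in F$,
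\[
\sB(T^{t_a}z^*)=\sB(T^{t_a}\hat z)=\sB(T^{s_a}\hat z)=\sB(T^{s_a}z)=\sB(z,g(a)).
\]
We have $s_a\le2N_k$. If $a,\tilde a\in F$ agree in all coordinates $i\ge j$, then $|s_a-s_{\tilde a}|\le\sum_{i<j}N_i\le N_j$. Since $T^{s_a}z\in\DD$, it follows from \eqref{eq:scales} that $g$ is tame. So $g$ is a copy of $z^*$ in $z$.

The $2^k$ times $t_a$ are distinct, so the average over $a$ of the probabilities in \eqref{eq:past} tends to $0$. Together with \eqref{eq:crowded} this gives
\[
\limsup_{k\to\infty}\int\Delta_k\,\rd\mu\le16\sqrt\delta+C/r,
\]
which proves the proposition. \qed

\subsection{Proof of Proposition \ref{prop:all}}
For $\zeta=(z^*,z)=((w^*,y),(w,y))$ define
\[
V_j\zeta=\big(T^{-n_j}z^*,\,T^{\vartheta_j(\zeta)}z\big),\qquad\vartheta_j(\zeta)=\theta_u(w),\qquad u=S_{-n_j}(w^*).
\]
Both components of $V_j\zeta$ have the scenery $\cS_uy$. For fixed $w^*$, the map $(w,y)\mapsto(\sigma^{\theta_u(w)}w,\cS_uy)$ is an automorphism, by Lemma \ref{lem:transport}(i). Hence $V_j$ is invertible and preserves $\mu$. By \eqref{eq:jump}, $\mu(\vartheta_j>N_j)\le2L_j^{-2}$.

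Choose $\varrho$, then $r$, and then $k_0$ by Proposition \ref{prop:one}, so that
\[
\int\Delta_{k_0}\,\rd\mu+m(Z\setminus\DD)+2\sum_{j\ge0}L_j^{-2}\le\varepsilon/4 .
\]
Put $\zeta_{k_0}=\zeta$ and $\zeta_{j+1}=V_j^{-\omega_j}\zeta_j$. Each $\zeta_k$ has law $\mu$ and is independent of $\omega$, and its first component is $z_k^*$. Define
\[
\Lambda(\zeta,\omega)=\Delta_{k_0}(\zeta)+\one\{z\notin\DD\}+\one\{\vartheta_j(\zeta_{j+1})>N_j\text{ for some }j\ge k_0\},
\]
so that $\EE\Lambda\le\varepsilon/4$. The $\sigma$-algebras $\mathcal G_k$ generated by $\zeta_k$ and $(\omega_j)_{j\ge k}$ decrease with $k$. By Doob's inequality, with probability at least $1-\varepsilon$,
\begin{equation}\label{eq:doob}
\EE[\Lambda\mid\mathcal G_k]\le1/4\quad\text{for all }k\ge k_0 .
\end{equation}
We show that \eqref{eq:doob} implies the conclusion. For $k=k_0$ it says that $\Lambda(\zeta,\omega)\le1/4$, which settles that case. Let $k>k_0$. For $x=(x_j)_{k_0\le j<k}\in\{0,1\}^{k-k_0}$ put
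\[
\zeta^x=V_{k_0}^{x_{k_0}}\cdots V_{k-1}^{x_{k-1}}\zeta_k,\qquad\Lambda^x=\Lambda\big(\zeta^x,(x,\omega_k,\omega_{k+1},\dots)\big).
\]
Given $\mathcal G_k$, the string $(\omega_j)_{k_0\le j<k}$ is uniformly distributed, and $\zeta=\zeta^x$ when $x$ is this string. So $\EE[\Lambda\mid\mathcal G_k]$ is the average of $\Lambda^x$ over $x$. Call $x$ \emph{good} if $\Lambda^x<1$. The string $(\omega_j)_{k_0\le j<k}$ is good.

The first component of $\zeta^x$ is $T^{-\sum_jx_jn_j}z_k^*$. The second is $T^{s_x}z$, where $s_x$ is the total time shift on the way from $\zeta_k$ to $\zeta^x$, minus that on the way from $\zeta_k$ to $\zeta$. If $x$ is good, then $T^{s_x}z\in\DD$, and on the way from $\zeta_k$ to $\zeta^x$ the shift at index $j$ lies in $[0,N_j]$. Hence $|s_x|\le N_k$ for good $x$. Also $|s_x-s_{\tilde x}|\le N_j$ if $x,\tilde x$ are good and agree in all coordinates $i\ge j$.

For each good $x$ take a copy $g_x:F_x\to\ZZ^{d'}$ which attains $\Delta_{k_0}(\zeta^x)$. Define
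\[
g(a,x)=S'_{s_x}(z)+g_x(a),\qquad x\text{ good},\ a\in F_x .
\]
The domain omits a proportion at most $\EE[\Lambda\mid\mathcal G_k]\le1/4$ of $\{0,1\}^k$. On the domain we have $T^{t_{(a,x)}}z_k^*\notin\CC$ and
\[
\sB(T^{t_{(a,x)}}z_k^*)=\sB(T^{s_x}z,g_x(a))=\sB(z,g(a,x)).
\]
The tameness conditions with $j\le k_0$ are inherited from the maps $g_x$. If $j>k_0$, the values at two points which agree in all coordinates $i\ge j$ differ by at most $2R_{k_0}+\varrho+N_j^{3/\kappa}\le R_j$. In the same way $|g|\le R_k$. So $g$ is a copy of $z_k^*$ in $z$, and $\Delta_k(z_k^*,z)\le1/4$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Let $\rho(w,y)=T^{\tau_1}(w,y)=(\sigma^{\tau_1}w,y)$. The map $\sigma^{\tau_1}$ shifts the two-sided i.i.d.\ sequence of excursions of the walk from $0$, so it is an ergodic automorphism of $(\Omega,\PP)$. Thus $\rho$ preserves $m$, and every $\rho$-invariant function depends on $y$ only.

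The Birkhoff sums of $S'_{\tau_1}$ under $\rho$ are the variables $S'_{\tau_i}$. By Theorem \ref{thm:returns} and Lemma \ref{lem:tight}, $S'_{\tau_1}=b\circ\rho-b$ for a measurable $b:Z\to\ZZ^{d'}$. By \eqref{eq:equiv} the map $z\mapsto\cS'_{-b(z)}y'(z)$ is $\rho$-invariant, so it equals $f(y)$ for a measurable $f:Y\to Y'$. This is the first identity in \eqref{eq:main}. The union of the translates of a $\nu'$-null set is null, and $y'$ has law $\nu'$. Hence $f_*\nu\ll\nu'$.

Applying the first identity at $z$ and at $T^nz$, and using \eqref{eq:equiv}, we get
\begin{equation}\label{eq:cocycle}
f(\cS_{S_n(w)}y)=\cS'_{S'_n(z)-b(T^nz)+b(z)}f(y).
\end{equation}
The walk is independent of $y$, and it visits each $v\in\ZZ^d$ with positive probability. So for almost every $y$ and all $v$, the point $f(\cS_vy)$ lies in the orbit of $f(y)$. Since $\cS'$ is free, there is a unique $c(v,y)$ with $f(\cS_vy)=\cS'_{c(v,y)}f(y)$. Uniqueness gives the cocycle identity, and it turns \eqref{eq:cocycle} into the second identity in \eqref{eq:main}. \qed

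\section{Proof of Theorem \ref{thm:factor}}\label{sec:factor}

Let $f,c,b$ be given by Theorem \ref{thm:main}.

\subsection{The index}
Let $c_1,b_1$ be the first coordinates of $c,b$, and put $q=\alpha'/\alpha$. For $s>0$, the operators $U_v\varphi=e^{\ri sc_1(v,\cdot)}\varphi\circ\cS_v$ form a unitary representation of $\ZZ^d$ on $L^2(\nu)$. Let $\varsigma_s$ be the spectral measure of the constant function $1$. It is a probability measure on $[-\pi,\pi)^d$, and $\int\phi_\xi^n\,\rd\varsigma_s=\int e^{\ri sc_1(S_n,y)}\,\rd m$. By \eqref{eq:main},
\[
\sup_{n\ge0}\Big|\int\phi_\xi^n\,\rd\varsigma_s-\phi_{\xi'}(se_1)^n\Big|\le2\int|e^{\ri sb_1}-1|\,\rd m\longrightarrow0\quad\text{as }s\to0 .
\]
Average over $n$ with the Poisson law of mean $x=j/\psi'(se_1)$, for $j=1,2$. This replaces $\phi_\xi^n$ by $e^{-x(1-\phi_\xi)}$, and likewise for $\xi'$. By Lemma \ref{lem:basic}, $e^{-x(1-\phi_\xi)}-e^{-x\psi}\to0$ uniformly on $[-\pi,\pi]^d$ as $x\to\infty$. So under $\varsigma_s$ the first two moments of $\exp(-\psi(t)/\psi'(se_1))$ tend to $e^{-1}$ and $e^{-2}$, and its variance tends to $0$. Consequently
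\begin{equation}\label{eq:shell}
\varsigma_s\big(C^{-1}s^q\le|t|\le Cs^q\big)\longrightarrow1\quad\text{as }s\to0 .
\end{equation}

If $|x_+|=|x_-|=1$, then $|x_+-1|^2\le2\RE(2-x_+-x_-)\le2|x_++x_--2|$. Taking $x_\pm=U_{\pm v}1$ gives the second of the following relations, and the first is the spectral theorem:
\begin{equation}\label{eq:moments}
\begin{split}
\int|e^{\ri sc_1(v,y)}-1|^2\,\rd\nu&=\int|e^{\ri\langle v,t\rangle}-1|^2\,\rd\varsigma_s,\\
\int|e^{\ri sc_1(v,y)}-1|^4\,\rd\nu&\le4\int|e^{\ri\langle v,t\rangle}-1|^4\,\rd\varsigma_s .
\end{split}
\end{equation}
Let $W_n=n^{-1/q}(c_1(ne_j,y))_{j\le d}$, and for $x\in\RR^d$ let $Q_s(x)=\sum_j|e^{\ri sx_j}-1|^2$. Apply \eqref{eq:shell} and \eqref{eq:moments} with $v=ne_j$ and with $sn^{-1/q}$ in place of $s$. For all small $s$ we obtain
\[
C^{-1}s^{2q}\le\liminf_n\EE Q_s(W_n)\le\limsup_n\EE Q_s(W_n)\le Cs^{2q},\qquad\limsup_n\EE Q_s(W_n)^2\le Cs^{4q}.
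\]
By L\'evy's truncation inequality the $W_n$ are tight. A subsequential limit $W$ satisfies
\[
\EE Q_s(W)\asymp s^{2q},\qquad\EE Q_s(W)^2\le Cs^{4q}.
\]
Now $Q_s(W)/s^2\to|W|^2$ as $s\to0$. If $q>1$, Fatou's lemma gives $W=0$, which contradicts the lower bound. If $q<1$, then $Q_s(W)/s^{2q}$ tends to $0$ almost surely and is bounded in $L^2$. Its mean then tends to $0$, which again contradicts the lower bound. So $q=1$, and (a) is proved.

\subsection{The dimension}
By (a), if $d\ne d'$ then $\alpha=\alpha'=2$.

\medskip\noindent\emph{Case $d=1$, $d'=2$.} By Theorem \ref{thm:returns} there is $R$ such that $m(|S'_{\tau_i}|\le R)\ge1/2$ for all $i$. By Lemma \ref{lem:basic}(iii), $\PP(\tau_i>n)\le1/4$ for $i\le G(n)/20$. So the expected number of times $j\le n$ with $|S'_j|\le R$ is at least $\frac14\lfloor G(n)/20\rfloor\asymp\sqrt n$. This is impossible, since that number is $O(G'(n))=O(\log n)$.

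\medskip\noindent\emph{Case $d=2$, $d'=1$.} We use the notation of Section \ref{sec:returns}. Write $y[R]$ for the restriction of the i.i.d.\ field $y$ to the ball of radius $R$ about $0$, and put $X_j=(\eta_v)_{0\le v<2^jr}$. We will show that $X_k$ can be read from two disjoint regions of $y$.

Fix $\varepsilon>0$. Since $X_0$ is determined by $y$ and $b$, truncating $b$ shows that $H(X_0\mid y)\le2\varepsilon r$ for large $r$. Given such an $r$, choose $R$ with $H(X_0\mid y[R])\le3\varepsilon r$, and put $H_j=H(X_j\mid y[R+R_j])$.

Let $\theta=\theta'_{2^jr}(w'(z))$. The map $T^\theta$ preserves $m$, and $X_{j+1}=(X_j,X_j\circ T^\theta)$. The scenery of $T^\theta z$ is $\cS_uy$ with $u=S_\theta(w)$. By Lemmas \ref{lem:transport}(ii) and \ref{lem:basic}(ii), $|u|\le R_j$ outside an event of probability $2L_j^{-2}$. When $|u|\le R_j$, the pair $(u,y[R+R_{j+1}])$ determines $(\cS_uy)[R+R_j]$. Hence
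\[
H_{j+1}\le2H_j+C\log R_j+2L_j^{-2}\,2^jr .
\]
Summing, we get $H_k\le4\varepsilon r2^k$ for all $k$, provided $r$ is large.

Now let $k\to\infty$, so that $R\le R_k$, and put $n=\lceil R_k^{10}\rceil$. For $i\le R_k^4$, the $i$-th return time $\tau'_i$ of $S'$ exceeds $n$ with probability $O(1/R_k)$. The expected number of times $j\le n$ with $|S_j|\le4R_k$ is $O(R_k^2\log n)$. Also $\max_{j\le n}|S_j|\le n$ with probability tending to $1$. So we can choose $i=i(k)\le R_k^4$ such that, with $u=S_{\tau'_i}(w)$, the event $E=\{4R_k<|u|\le n\}$ has probability tending to $1$.

Put $A=y[2R_k]$. Let $A'=(u,(\cS_uy)[2R_k])$ on $E$, and let $A'=*$ off $E$. The map $T^{\tau'_i}$ preserves $m$ and does not change $y'$. Therefore
\[
H(X_k\mid A)\le H_k,\qquad H(X_k\mid A')\le H_k+o(2^k).
\]
For each fixed $u$ with $|u|>4R_k$ the two balls are disjoint, so
\[
m\big(A=a,\ A'=(u,a')\big)\le m(A=a)\,m(A=a').
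\]
Thus the joint law of $(A,A')$ is at most $Cn^2$ times the product of the law of $A$ with a probability measure. This gives $I(A;A')\le\log(Cn^2)=o(2^k)$. By \eqref{eq:info},
\[
r2^kH(\chi)=H(X_k)\le8\varepsilon r2^k+o(2^k),
\]
which is false when $8\varepsilon<H(\chi)$. This proves (b). \qed

\section{Proof of Theorem \ref{thm:iso} and Corollary \ref{cor:polygon}}\label{sec:iso}

\subsection{Proof of Theorem \ref{thm:iso}}
Theorem \ref{thm:factor} gives $\alpha=\alpha'$. Apply Theorem \ref{thm:main} to the isomorphism $\Phi$ and to its inverse, obtaining $(f,c,b)$ and $(f',c',b')$. Let $\mathsf n=\mathsf n(N)$ be an independent random time which equals $i\ge0$ with probability $(1-\lambda)\lambda^i$, where $\lambda=e^{-1/N}$. Let $\pi_N$ be the law of $S_{\mathsf n}$. Recall that $n^{-1/\alpha}S_n$ converges in law, and that the limit has characteristic function $e^{-\psi}$.

\medskip\noindent\emph{Step 1: tightness in a fixed scenery.} We have $y=\cS_{b'(\Phi z)}f'(y')$, where $f'_*\nu'\ll\nu$ and $w'$ is independent of $y'$. Summing over the possible values of $b'$ shows that the joint law of $(w',y)$ is absolutely continuous with respect to $\PP'\times\nu$. So for almost every $y$, the conditional law of $w'$ is absolutely continuous with respect to $\PP'$. It follows that the variables $N^{-1/\alpha}S'_{\mathsf n}$, $N\ge1$, are tight given $y$.

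By the ergodic theorem, for almost every $y$ the conditional law of $b(T^{\mathsf n}z)$ converges to the law of $b$ as $N\to\infty$. By \eqref{eq:main}, the variables $N^{-1/\alpha}c(S_{\mathsf n},y)$ are therefore tight for almost every fixed $y$. Hence there are a constant $K_1$ and a set $A_1\subset Y$ of positive measure such that
\begin{equation}\label{eq:quenched}
\pi_N\{u:|c(u,y)|\le K_1N^{1/\alpha}\}>3/4\qquad\text{for all }y\in A_1,\ N\ge1 .
\end{equation}

\medskip\noindent\emph{Step 2: a Lipschitz bound.} The Fourier transform of $\pi_N$ is $(1-\lambda)/(1-\lambda\phi_\xi)$, whose modulus is at most $C/(1+N|t|^\alpha)$. If $|v|\le\delta N^{1/\alpha}$, Parseval's identity gives
\[
\sum_u|\pi_N(u)-\pi_N(u-v)|^2\le CN^{-d/\alpha}\int_{\RR^d}\frac{\min(1,\delta^2|t|^2)}{(1+|t|^\alpha)^2}\,\rd t .
\]
The integral tends to $0$ with $\delta$, because $2\alpha>d$. Since $N^{-1/\alpha}S_{\mathsf n}$ is tight, we can apply the Cauchy--Schwarz inequality on a ball of radius $CN^{1/\alpha}$. It gives $\delta>0$ such that $\pi_N$ and $\pi_N(\cdot-v)$ are within $1/2$ in total variation whenever $|v|\le\delta N^{1/\alpha}$.

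Let $v\ne0$, suppose that $y,\cS_vy\in A_1$, and take $N=\lceil(|v|/\delta)^\alpha\rceil$. By \eqref{eq:quenched} there is $u$ for which both $|c(u,y)|$ and $|c(u-v,\cS_vy)|$ are at most $K_1N^{1/\alpha}$. The cocycle identity now gives an integer $K_2$ such that
\begin{equation}\label{eq:lip}
|c(v,y)|\le K_2\|v\|_1\qquad\text{whenever }y,\cS_vy\in A_1 .
\end{equation}

\medskip\noindent\emph{Step 3: a bounded orbit map.} We use McShane's extension formula; compare \cite[Theorem B]{Aus2}. Define $a:Y\to\ZZ^{d'}$ by its coordinates,
\[
a_j(y)=\min\{c_j(u,y)+K_2\|u\|_1:\ \cS_uy\in A_1\}.
\]
The set is non-empty by ergodicity, and it is bounded below by \eqref{eq:lip}. Since
\[
c_j(v,y)+a_j(\cS_vy)=\min\{c_j(u,y)+K_2\|u-v\|_1:\ \cS_uy\in A_1\},
\]
the cocycle $c(v,y)+a(\cS_vy)-a(y)$ is bounded. Replace $c$ by this cocycle, $f(y)$ by $\cS'_{a(y)}f(y)$, and $b(z)$ by $b(z)-a(y)$. Then \eqref{eq:main} still holds, and \eqref{eq:linear} holds for some $M$.

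It follows that $n^{-1/\alpha}(S'_n-MS_n)\to0$ in probability. Comparing the limit laws gives $\psi'(t)=\psi(M^\top t)$. As $\psi'$ vanishes only at $0$, the map $M^\top$ is injective and $d'\le d$. By symmetry $d=d'$, and $M$ is invertible.

\medskip\noindent\emph{Step 4: a stable orbit equivalence.} Choose $v,v'$ such that $\{b=v,\ b'\circ\Phi=v'\}$ has positive measure, and put $\bar f=\cS_{v'}\circ f'\circ\cS'_v$. Then $A=\{y:\bar f(f(y))=y\}$ has positive measure, and $f$ is injective on $A$. Both $f$ and $\bar f$ map orbits into orbits. So, after removing a null set, two points of $A$ lie in the same orbit exactly when their images do. The measure $f_*(\nu|_A)$ is then invariant under the orbit relation of $\cS'$ restricted to $f(A)$, and it is absolutely continuous. By ergodicity it is a multiple of $\nu'|_{f(A)}$. \qed

\subsection{Proof of Corollary \ref{cor:polygon}}
Theorem \ref{thm:iso} gives a bounded orbit map $(f,c)$ whose mean $M$ is orthogonal. Write $\|v\|_P=\sum_ih_i|\langle u_i,v\rangle|$ for the support function of $P$. We will prove that
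\begin{equation}\label{eq:support}
\|Mv\|_{P'}\le\|v\|_P\qquad\text{for all }v\in\ZZ^2\setminus\{0\}.
\end{equation}
This says that $M^\top P'\subset P$. By symmetry $P'$ also contains a congruent copy of $P$. The two support functions then have the same integral over the unit circle, and so $M^\top P'=P$.

Let $y'_1,\dots,y'_{J'}$ be the stripe sequences of $f(y)$. Let $X_n(y)$ list, for each $i$, the symbols of $y'_i$ at the integers between $0$ and $n\langle u'_i,Mv\rangle$. Fix $\varepsilon>0$. Under $\nu'$ these symbols are independent, so any set of at most $\exp(n\|Mv\|_{P'}-\varepsilon n)$ lists has probability $o(1)$, uniformly. The same is true under $f_*\nu\ll\nu'$. As $\varepsilon$ is arbitrary,
\begin{equation}\label{eq:lower}
H(X_n)\ge n\|Mv\|_{P'}-o(n).
\end{equation}

Let $K_3$ bound all the functions $|\langle u_i',c(v,\cdot)\rangle|$. Let $\Pi(y)$ record $c(v,y)$ and the symbols $y'_i(l)$ with $|l|\le K_3$. It takes finitely many values. The sequence $(\Pi(\cS_{jv}y))_{0\le j<n}$ determines $y'_i$ between $0$ and $\langle u_i',c(nv,y)\rangle$. By \eqref{eq:linear} and bounded convergence, the conditional entropy of $X_n$ given this sequence is $o(n)$.

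Choose $R$ such that the conditional entropy of $\Pi$, given the colours of $y$ within distance $R$ of $0$, is less than $\varepsilon$. For $x\in\ZZ^2$ let $A_x$ list the colours of $y$ in the tube of sites within distance $R$ of $\{x+jv:0\le j<n\}$. Then $H(X_n\mid A_0)\le\varepsilon n+o(n)$.

Fix $x$ orthogonal to $v$ with $|x|>2R$. Since $f(\cS_xy)$ is a translate of $f(y)$ by a bounded vector, $H(X_n\mid X_n\circ\cS_x)=O(1)$. So $H(X_n\mid A_x)\le\varepsilon n+o(n)$ as well. The two tubes are disjoint, and hence the $y_0$-colours of the first are independent of its stripe colours and of $A_x$ jointly. Thus $I(A_0;A_x)$ is at most the entropy of the stripes meeting the first tube, which is at most $n\|v\|_P+O(1)$. By \eqref{eq:info},
\[
H(X_n)\le n\|v\|_P+2\varepsilon n+o(n).
\]
Together with \eqref{eq:lower} this proves \eqref{eq:support}. \qed

\appendix
\section{Proofs of auxiliary results}

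\begin{proof}[Proof of Lemma \ref{lem:tight}]
The map $\tilde\rho(x,v)=(\rho x,v+D(x))$ preserves the product of $m$ with counting measure on $\ZZ^d$. Let $\varphi$ be the indicator of $X\times\{0\}$. By the mean ergodic theorem, $n^{-1}\sum_{i<n}\varphi\circ\tilde\rho^{-i}$ converges in $L^2$ to an invariant function $\bar\varphi\ge0$. Each average is a probability vector in $v$, so $\sum_v\bar\varphi(x,v)\le1$. The integral of $\varphi\circ\tilde\rho^{-i}$ over $X\times\{|v|\le R\}$ is the probability that the $i$-th sum has norm at most $R$. Tightness therefore gives $\int\bar\varphi=1$, so $\bar\varphi(x,\cdot)$ is a probability vector for almost every $x$. Let $b(x)$ be the lexicographically least point at which it is maximal. Invariance gives $b(\rho x)=b(x)+D(x)$.
\end{proof}

For $0<\lambda<1$ put
\[
g_\lambda(v)=\sum_{i\ge0}\lambda^i\PP(S_i=v)=\frac1{(2\pi)^d}\int_{[-\pi,\pi]^d}\frac{e^{-\ri\langle v,t\rangle}}{1-\lambda\phi_\xi(t)}\,\rd t .
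\]

\begin{proof}[Proof of Lemma \ref{lem:basic}]
Part (i) is the standard concentration bound for a non-degenerate walk \cite[\S7]{Spi}. For (ii), use $|S_n|^\kappa\le\sum_{i<n}|w_i|^\kappa$, Markov's inequality and the Borel--Cantelli lemma.

The first three claims of (iii) follow from the Markov property at the first visit. For $\lambda=e^{-1/n}$ they also give
\begin{equation}\label{eq:abel}
e^{-1}G(n)\le g_\lambda(0)\le2G(n).
\end{equation}
Since $\EE\lambda^{\tau_1}=1-1/g_\lambda(0)$, we have $(1-e^{-1})\PP(\tau_i>n)\le1-\EE\lambda^{\tau_i}\le i/g_\lambda(0)$. This proves the last claim of (iii).

Assume \textbf{A1} or \textbf{A2}. The estimates for $1-\phi_\xi$ hold near $0$ by assumption. They hold elsewhere because the support generates $\ZZ^d$, so that $\phi_\xi(t)\ne1$ for $t\ne0$. By \eqref{eq:abel}, $G(n)\asymp\int_{[-\pi,\pi]^d}(n^{-1}+|t|^\alpha)^{-1}\rd t$, which has the stated order. The truncation inequality gives $\PP(|\xi|>x)\le C/x$. So \textbf{A0} holds with $\kappa=1/2$ and large $K$.
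\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:transport}]
We may assume $u\ne0$. The number of visits to $0$ minus the number of visits to $u$ starts at $1$, and it first vanishes at a visit to $u$. So $S_{\theta_u}=u$ when $\theta_u$ is finite. Suppose that two times $n<n'$ had the same image $l$. Then $S_n=S_{n'}$, and the visits to $S_n$ and $S_n+u$ balance on both $[n,l]$ and $[n',l]$. They then balance on $[n,n'-1]$, contrary to the minimality of $l$. This proves injectivity.

Let $\Gamma_i$ be the number of visits to $u$ during the $i$-th excursion from $0$, and let $q_u=\PP(\Gamma_1\ge1)$. The walk is irreducible and recurrent, and counting measure is invariant. So the $\Gamma_i$ are i.i.d.\ with mean $1$. Given that $\Gamma_1\ge1$, it is geometric, necessarily with mean $1/q_u$. Hence $\EE\Gamma_1^2\le2/q_u$. If $\theta_u>\tau_j$, then $\Gamma_1+\dots+\Gamma_i<i$ for all $i\le j$. By the ballot theorem \cite{Tak}, the latter event has probability $\EE(1-j^{-1}\sum_{i\le j}\Gamma_i)^+$. Thus
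\begin{equation}\label{eq:ballot}
\PP(\theta_u>\tau_j)\le\sqrt{2/(jq_u)} .
\end{equation}
In particular $\theta_u<\infty$ almost surely.

Next we show that
\begin{equation}\label{eq:escape}
1/q_u\le CG(n),\qquad\text{where }n=\lceil2+|u|\rceil^4 .
\end{equation}
The left side is the expected number of visits to $0$ before the first visit to $u$. It is the limit as $\lambda\uparrow1$ of $g_\lambda(0)-g_\lambda(u)g_\lambda(-u)/g_\lambda(0)$. Since $g_\lambda(\pm u)\le g_\lambda(0)$, this expression is at most
\[
2g_\lambda(0)-g_\lambda(u)-g_\lambda(-u)=\frac2{(2\pi)^d}\int(1-\cos\langle u,t\rangle)\RE\frac1{1-\lambda\phi_\xi(t)}\,\rd t .
\]
We have $\RE(1-\phi_\xi(t))\ge|t|^2/C$ on $[-\pi,\pi]^d$, by \cite[\S7]{Spi}. So for $\lambda\ge1/2$ the region $|t|\le n^{-1/2}$ contributes at most $C|u|^2n^{-d/2}\le C$. On the remaining region we may let $\lambda\uparrow1$. There, with $\lambda_n=e^{-1/n}$,
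\[
|1-\lambda_n\phi_\xi|\le n^{-1}+|1-\phi_\xi|\le C|1-\phi_\xi|,\qquad\RE(1-\lambda_n\phi_\xi)\ge\lambda_n\RE(1-\phi_\xi).
\]
Hence $\RE(1-\phi_\xi)^{-1}\le C\RE(1-\lambda_n\phi_\xi)^{-1}$ on this region. The right side is non-negative everywhere, so the region contributes at most $Cg_{\lambda_n}(0)\le CG(n)$. This proves \eqref{eq:escape}.

Finally let $L$ be large and $|u|\le e^{L^2}$. Put $n=\lceil e^{5L^2}\rceil$ and $j=\lceil8L^4/q_u\rceil$. Then $j\le CL^4G(n)$ by \eqref{eq:escape}, and $\PP(\theta_u>\tau_j)\le\frac12L^{-2}$ by \eqref{eq:ballot}. Let $i$ be least with $2^i\ge L^7$, and put $N=n^{K^i}$. By \textbf{A0}, $G(N)\ge L^7G(n)$. So Lemma \ref{lem:basic}(iii) gives $\PP(\tau_j>N)\le\frac12L^{-2}$. Since $\log N=K^i\log n\le L^{C_0}$ for a constant $C_0$, part (ii) follows.
\end{proof}

\end{document}
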